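# On the size of graph realizations in the holographic entropy cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every point of the holographic entropy cone (HEC) on $n$ terminals is the vector of minimum cuts of a weighted graph. Let $m(n)$ be the least number of vertices that suffices for all points. Avis and Hernández-Cuenca bounded $m(n)$ by the number of intersecting antichains on $n$ elements, and asked whether $\log_2 m(n)$ is bounded by a polynomial. The lower bounds known so far are singly exponential. We show that the antichain bound has the correct exponent:
$$\log_2 m(n)=(1+o(1))\binom{n}{\lfloor n/2\rfloor}.$$
The same holds for the number of vertices needed to realize the extreme rays. This also closes the exponential gap between the known upper and lower bounds for mimicking networks.

## 1 Introduction

Bao et al. [2] introduced the holographic entropy cone $H_n$ to describe the entropies of quantum states with classical gravitational duals. They showed that its points are exactly the vectors of minimum cuts between sets of terminals in weighted graphs, and that graphs of bounded size are enough. Let $m(n)$ be the least number of vertices with which every point of $H_n$ can be realized, and let $m_{ext}(n)$ be the corresponding number for the extreme rays. Avis and Hernández-Cuenca [1] improved the bound of [2] to $m(n)\le M(n)$, the number of pairwise intersecting antichains of subsets of an $n$-set. Small cases suggested that this is far from tight. They asked whether $\log_2 m(n)$ and $\log_2 m_{ext}(n)$ are polynomially bounded [1, Problems 1 and 4].

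The same quantity occurs in network algorithms, where a graph with the same terminal cuts as a given one is called a *mimicking network* (Hagerup et al. [5]). There, antichain bounds were found by Chambers and Eppstein [3] and by Khan and Raghavendra [8]. Krauthgamer and Rika [10] proved a lower bound of $2^{\Omega(n)}$, and [8] gives $m(n)\ge 2^{n/2}$. These proofs count dimensions, so they cannot give more than $2^n$ edges. Karpov, Pilipczuk and Zych-Pawlewicz [7] constructed graphs of nearly the antichain size in which no two vertices can be merged. That does not exclude an unrelated smaller graph with the same cuts. The gap between one and two exponentials is still recorded in [4].

We prove that the antichain bound is asymptotically tight in the exponent, with no restriction on the realizing graph. The idea is that a small number of cut values force a layered system of saturated edges to appear in every realization. Almost every terminal set of one fixed size near $n/2$ then attaches one bit to each of these edges. A counting inequality, which turns out to be an equation, shows that all combinations of the bits occur.

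Section 2 fixes notation and states the result. Section 3 proves a lower bound for directed flow networks with $O(n^2)$ sources and sinks. Section 4 embeds such a network in an undirected graph with only $n$ terminals, and Section 5 combines the two parts. Remaining problems are given in the conclusion.

## 2 Definitions and basic results

Let $[n]=\{1,\dots,n\}$ be the set of *terminals*. Adding the purifying vertex $\infty$ gives the *extended terminals* $T=[n]\cup\{\infty\}$. We consider finite graphs with nonnegative edge weights whose vertex set contains $T$. For a vertex set $W$, let $\|C(W)\|$ be the total weight of the edges with exactly one end in $W$. We write $I+u$ and $I-u$ for adding and removing an element.

A *cut for* $I\subseteq T$ is a vertex set $W$ with $W\cap T=I$. The least weight of such a cut is $S_I$, and a cut of that weight is a *min-cut*. Since $S_I=S_{T\setminus I}$, all these values are determined by the vector $S=(S_I)_{\varnothing\ne I\subseteq[n]}$, which the graph is said to *realize*. The realizable vectors form the convex polyhedral cone $H_n\subset\mathbb R^{2^n-1}$ [1, 2].

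**Theorem 1.** *Both $\log_2 m(n)$ and $\log_2 m_{ext}(n)$ are equal to*
$$\left(1+O\!\left(\frac{\log^2 n}{n}\right)\right)\binom{n}{\lfloor n/2\rfloor}.$$

We will use the following standard facts (cf. [1, Theorem 1] and [8]).

**Lemma 1.** *The function $I\mapsto S_I$ is submodular. Moreover:*

*(a) Let $W,W'$ be min-cuts for $I,I'$. If $S_I+S_{I'}=S_{I\cap I'}+S_{I\cup I'}$, and in particular if $I\subseteq I'$, then $W\cap W'$ and $W\cup W'$ are min-cuts for $I\cap I'$ and $I\cup I'$.*

*(b) Each $I$ has a min-cut $W_I$ contained in all its other min-cuts. If $I\cap J=\varnothing$, then $W_I\cap W_J=\varnothing$.*

*Proof.* Submodularity and (a) follow from
$$\|C(W)\|+\|C(W')\|\ge\|C(W\cap W')\|+\|C(W\cup W')\|\ge S_{I\cap I'}+S_{I\cup I'}.$$
For (b), take $W_I$ to be the intersection of all min-cuts for $I$. If $I\cap J=\varnothing$, the complement of $W_J$ is a min-cut for $T\setminus J\supseteq I$. By (a), $W_I\setminus W_J$ is then a min-cut for $I$, so it equals $W_I$. ∎

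A *flow network* is a digraph with positive arc capacities and two disjoint vertex sets, the *sources* $\Sigma$ and the *sinks* $\Theta$. Among these, distinct sources $\sigma_0,\dots,\sigma_n$ and distinct sinks $\tau_0,\dots,\tau_n$ are distinguished. The network is *proper* if no arc enters a source or leaves a sink. For $X\subseteq\Sigma$ and $Y\subseteq\Theta$, let $F(X,Y)$ be the value of a maximum flow from $X$ to $Y$, with flow conserved at all other vertices.

**Definition 1.** Let $\mathcal A$ be a family of subsets of $[n]$. The *test pairs* are the pairs $(X,Y)$ with $|X|,|Y|\le2$, together with the pairs
$$X_A=\{\sigma_0\}\cup\{\sigma_j:j\in A\},\qquad Y_A=\{\tau_0\}\cup\{\tau_j:j\in[n]\setminus A\},\qquad A\in\mathcal A.$$
Two flow networks with the same sources and sinks are *$\mathcal A$-equivalent* if their values of $F$ agree on all test pairs.

## 3 A flow network with no small equivalent

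**Theorem 2.** *Let $\mathcal A$ be a family of $L\ge2$ subsets of $[n]$, all of size $r$. There is a proper flow network $\mathcal N$ with $O(n^2)$ sources and sinks such that every $\mathcal A$-equivalent flow network has at least $2^L$ vertices.*

### 3.1 The network

We first build an acyclic digraph $\mathcal D$, whose vertices we call *nodes*. Subsets of $[n]$ are identified with bitstrings of length $n$. The nodes are divided into the following *layers*, where $0\le i\le n$.

- $V$ and $O$ each have a node $(A,t)$ for every $A\in\mathcal A$ and every *kind* $t\in\{1,2\}$.
- $B_i$ and $D_i$ each have a node $(x,a)$ for every $x\subseteq\mathcal A$ and $a\in\{0,1\}^i$. We identify $B_0$ with $D_0$.
- $Z_i$ has a node $(x,A,a)$ for every $A\in x\subseteq\mathcal A$ and $a\in\{0,1\}^i$.

The *address* of a node is $A$ in the layers $V,O,Z_0$, and $a$ in the layers $B_n,D_n,Z_n$. A node of the last three layers has a *sign*: positive if $a\in x$, negative if $a\in\mathcal A\setminus x$, and neutral otherwise. The arcs are as follows.

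1. Arcs from $B_i$ to $B_{i-1}$ delete the last bit of $a$. Arcs from $D_{i-1}$ to $D_i$, and from $Z_{i-1}$ to $Z_i$, append either bit to $a$.
2. For $A\in\mathcal A$, the node $(x,A)\in D_n$ has an arc to $(x\cup\{A\},A)\in Z_0$.
3. The node $(A,1)\in V$ has arcs to all positive nodes of $B_n$ with address $A$. The node $(A,2)\in V$ has arcs to all such nodes of $D_n$.
4. The node $(A,1)\in O$ has arcs from all negative nodes of $Z_n$ with address $A$. The node $(A,2)\in O$ has arcs from all such nodes of $D_n$.

So the layers form a chain
$$V\to B_n\to\cdots\to B_1\to D_0\to\cdots\to D_n\to Z_0\to\cdots\to Z_n\to O,$$
with the two additional connections $V\to D_n\to O$. Paths may consist of a single node. For a layer $K$, let $K_{in}$ be the union of $K$ and the layers with an arc into $K$, and define $K_{out}$ dually. We note two properties.

**(D1)** No path leads from a node of $V$ to a node of $O$ with the same address. This holds because $x$ never loses an element along an arc.

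**(D2)** Every path from $K_{in}$ to $K_{out}$ meets $K$. This can be read off the chain.

Nodes of $V\cup O$ have *mass* $h=L^22^L$, and all other nodes have mass 1. We write $\mu(P)$ for the total mass of a node set $P$.

Each layer carries some functions, called its *attributes*:

- on every layer, a constant function;
- on $B_i,D_i,Z_i$, each bit of $a$, and on $V,O,Z_0$, each bit of the address;
- on $B_n,D_n,Z_n$, the sign;
- on $V$ and $O$, the kind, and for each $j\in[n]$ the two pairs $(\text{kind},\ \text{bit } j)$ and $(|A\cap[j-1]|,\ |A\cap[j]|)$.

A *type* is the set, possibly empty, on which a given attribute of a given layer takes a given value. Each layer is itself a type. Each attribute of the last form has $O(n)$ possible values, so there are $O(n^2)$ types in all.

To obtain $\mathcal N$, replace each node $v$ by an arc $v'v''$ of capacity $\mu(v)$, and each arc $uv$ by $u''v'$. For each type $P$, add a source $\sigma_P$, a sink $\tau_P$, and arcs $\sigma_Pv'$ and $v''\tau_P$ for all $v\in P$. All arcs other than the $v'v''$ receive a capacity exceeding the total mass. By the max-flow min-cut theorem, $F(X,Y)$ is the least mass of a node set meeting every path of $\mathcal D$ from a type with source in $X$ to a type with sink in $Y$.

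Put $\sigma_0=\sigma_V$ and $\tau_0=\tau_O$. For $j\in[n]$, let $\sigma_j$ be the source of the type "bit $j$ is 0" in $O$, and let $\tau_j$ be the sink of the type "bit $j$ is 1" in $V$. All members of $\mathcal A$ have the same size. So a node set separating $X_A$ from $Y_A$ must contain every node of $V\cup O$ whose address differs from $A$. By (D1) these nodes suffice, and hence
$$F(X_A,Y_A)=4(L-1)h.\tag{3.1}$$

### 3.2 Bottlenecks

For the rest of the section, $\mathcal N'$ is any flow network $\mathcal A$-equivalent to $\mathcal N$, and $c$ is its capacity function. A vertex *reaches* another if $\mathcal N'$ has a path between them in that direction, possibly of length zero. Thus $\sigma_P$ reaches $\tau_Q$ if and only if $\mathcal D$ has a path from $P$ to $Q$. For arcs $e,e'$ we write $e\prec e'$ if the head of $e$ reaches the tail of $e'$.

**Lemma 2.** *For each layer $K$ there is a vertex set $W_K$ of $\mathcal N'$ that contains the sources of all types in $K_{in}$ and none of the sinks of types in $K_{out}$. The set $E_K$ of arcs leaving $W_K$ has subsets $E_P$, one for each type $P$ of $K$, with the following properties.*

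*(a) The sets $E_P$ belonging to any one attribute partition $E_K$, and $c(E_P)=\mu(P)$.*

*(b) Let $v$ be an end of $e\in E_K$. Then $e\in E_P$ if and only if $\sigma_P$ reaches $v$, and also if and only if $v$ reaches $\tau_P$.*

*(c) Let $P,Q$ be types of any layers, $e\in E_P$ and $e'\in E_Q$. If $e=e'$ or $e\prec e'$, then $\mathcal D$ has a path from $P$ to $Q$.*

*(d) Suppose $\mathcal D$ has an arc from layer $K$ to layer $K'$, and let $P,Q$ be types of $K,K'$. There is a nonnegative matrix $\gamma$ on $E_P\times E_Q$, supported on pairs $e\prec e'$, with row sums at most $c(e)$, column sums at most $c(e')$, and total $F(\sigma_P,\tau_Q)$.*

*Proof.* Let $X$ be the set of sources of types in $K_{in}$, and $Y$ the set of sinks of types in $K_{out}$. By (D2),
$$F(\{\sigma_K,\sigma\},\{\tau_K,\tau\})=\mu(K)\qquad\text{for all }\sigma\in X,\ \tau\in Y.$$
So a maximum flow from $\sigma_K$ to $\tau_K$ in $\mathcal N'$ has value $\mu(K)$, and its residual network has no path from $X$ to $Y$. Let $W_K$ be the set reached from $X$ in this residual network. Then $c(E_K)=\mu(K)$.

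Let $E_P$ consist of the arcs of $E_K$ whose tail is reached by $\sigma_P$ and whose head reaches $\tau_P$. This set separates $\sigma_P$ from $\tau_P$, so $c(E_P)\ge\mu(P)$. If $P\ne P'$ belong to the same attribute, then $\sigma_P$ does not reach $\tau_{P'}$, so $E_P$ and $E_{P'}$ are disjoint. Summing over the values of the attribute proves (a). The same non-reachability then gives (b). In (c), $\sigma_P$ reaches $\tau_Q$.

For (d), decompose a maximum flow from $\sigma_P$ to $\tau_Q$ into paths. Each path leaves both $W_K$ and $W_{K'}$, so we may choose on it arcs $e\in E_K$ and $e'\in E_{K'}$. By (b), $e\in E_P$ and $e'\in E_Q$. Since $\mathcal D$ has no path from $K'$ to $K$, part (c) shows that $e$ comes strictly before $e'$. Let $\gamma(e,e')$ be the flow on the paths for which this pair was chosen. ∎

By (a), the arcs of $E_K$ inherit all attributes of $K$. In particular we may speak of their signs and addresses, and we write $E_K^a$ for the arcs with address $a$. By (c) with $e=e'$, any two attribute values of an arc are taken together by some node of $K$.

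The next lemma is the only place where the pairs $(X_A,Y_A)$ are used.

**Lemma 3.** *Every arc of $E_V\cup E_O$ has its address in $\mathcal A$. For $A\in\mathcal A$, there are no $e\in E_V^A$ and $e'\in E_O^A$ with $e\prec e'$.*

*Proof.* The pairs $(|A\cap[j-1]|,|A\cap[j]|)$ inherited by an arc of $E_V\cup E_O$ are consistent with one another and with its bits. They therefore form a sequence from $0$ to $r$ whose increments are those bits. So every such arc has an address of size $r$.

For each type $P$ of $K\in\{V,O\}$, fix a maximum flow $f_P$ from $\sigma_P$ to $\tau_P$, decomposed into paths. Its value is $c(E_P)$. Hence it saturates $E_P$, and each of its paths uses exactly one arc of $E_K$. The *initial part* of the path, before this arc, lies in $W_K$. The *final part*, after it, lies outside $W_K$.

Fix $A\in\mathcal A$. Let $R_V$ be the set of vertices that reach some $\tau_j$ with $j\in[n]\setminus A$. Let $R_O$ be the set of vertices reached by some $\sigma_j$ with $j\in A$. These sets are disjoint, because $\mathcal D$ has no path from $O$ to $V$.

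For $e\in E_V\setminus E_V^A$, let $j(e)$ be the least element of its address that is not in $A$. Send $c(e)$ units from $\sigma_0$ through $e$ to $\tau_{j(e)}$. Use the initial parts of the paths of $f_V$ through $e$, and the final parts of the paths through $e$ of the flow for the type "bit $j(e)$ is 1".

Suppose final parts used for $e$ and for $\tilde e$ share a vertex. By Lemma 2(b), both addresses then contain both $j(e)$ and $j(\tilde e)$, so $j(e)=j(\tilde e)$. Thus final parts taken from different flows are disjoint, and all these routes together respect the capacities. They lie in $R_V$.

Symmetrically, for $e\in E_O\setminus E_O^A$, let $j$ be the least element of $A$ missing from its address, and send $c(e)$ units from $\sigma_j$ through $e$ to $\tau_0$. These routes respect the capacities and lie in $R_O$.

The sum is a flow from $X_A$ to $Y_A$ of value $4Lh-c(E_V^A)-c(E_O^A)$. By (3.1),
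$$c(E_V^A)+c(E_O^A)\ge4h.$$
This holds for all $L$ members of $\mathcal A$, and $c(E_V)+c(E_O)=4Lh$. So equality holds for each $A$, no other address occurs, and the flow just built is maximum.

Now suppose $e\in E_V^A$, $e'\in E_O^A$ and $e\prec e'$. Form a walk that starts along a path of $f_V$ through $e$, continues from $e$ to $e'$, and ends along a path of $f_O$ through $e'$. By Lemma 2(b), the head of $e$ is not in $R_V$, and so neither is any later vertex of the walk. Likewise, the tail of $e'$ and all earlier vertices are outside $R_O$.

Hence the part of the walk from $e$ to $e'$, inclusive, carries no flow. The part before $e$ carries only flow from paths of $f_V$, and it has spare capacity because the paths through $e$ were not used. The same applies to the part after $e'$. So the flow can be augmented, a contradiction. ∎

### 3.3 Labels

Define the *label* of an arc $e$ of $\mathcal N'$ by
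$$x(e)=\{A\in\mathcal A:\ e_0\prec e\ \text{ for some } e_0\in E_V^A\}.$$
It depends only on the tail of $e$, and $e\prec e'$ implies $x(e)\subseteq x(e')$.

A *coupling* from an arc set $E$ to an arc set $E'$ is a nonnegative matrix on $E\times E'$, supported on pairs $e\prec e'$, with row sums $c(e)$ and column sums $c(e')$. Two couplings compose to a coupling by the rule $\sum_{e'}\gamma(e,e')\gamma'(e',e'')/c(e')$. Let $E_+$ and $E_-$ be the sets of positive and negative arcs of $E_{D_n}$.

**Lemma 4.**

*(a) A positive arc $e$ of $E_{B_n}$ or $E_{D_n}$ has its address in $x(e)$. A negative arc $e$ of $E_{D_n}$ or $E_{Z_n}$ has its address in $\mathcal A\setminus x(e)$.*

*(b) For every $a\subseteq[n]$ there are couplings from $E_{B_n}^a$ to $E_{D_0}$, from $E_{D_0}$ to $E_{D_n}^a$, and from $E_{Z_0}$ to $E_{Z_n}^a$.*

*(c) There are couplings from $E_+$ to $E_{Z_0}$ and from $E_-$ to $E_{Z_0}$ that pair only arcs with equal addresses.*

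*Proof.* (a) Let $P$ be the positive type of $B_n$ or of $D_n$. Let $Q$ be the type of $V$ of kind 1 or kind 2, respectively. Every node of $P$ has an arc from $Q$, and $h\ge\mu(P)$, so $F(\sigma_Q,\tau_P)=\mu(P)$. By Lemma 2(d), each $e\in E_P$ has some $e_0\in E_Q$ with $e_0\prec e$.

Every path of $\mathcal D$ from $Q$ to the layer of $P$ is a single arc, and it preserves the address. Applying Lemma 2(c) to the attributes $(\text{kind},\text{bit } j)$ shows that $e_0$ and $e$ have the same address. By Lemma 3 this address is in $\mathcal A$, and hence in $x(e)$.

Dually, a negative arc $e$ satisfies $e\prec e'$ for some $e'\in E_O$ with the same address. By Lemma 3 this address lies in $\mathcal A$ but not in $x(e)$.

(b) Appending a fixed bit $b$ matches $D_{i-1}$ perfectly with the type $P$ of $D_i$ given by "bit $i$ is $b$". So $F(\sigma_{D_{i-1}},\tau_P)=\mu(D_{i-1})=\mu(P)$, and Lemma 2(d) gives a coupling from $E_{D_{i-1}}$ to $E_P$. By Lemma 2(c), it pairs only arcs that agree in their first $i-1$ bits. Choose $b=a_i$, restrict to arcs whose bits agree with those of $a$, and compose over $i=1,\dots,n$. The layers $Z_i$ are treated in the same way, and the layers $B_i$ dually.

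(c) The arcs of $\mathcal D$ match the positive nodes of $D_n$ perfectly with $Z_0$, and likewise the negative nodes. These arcs preserve the address. Apply Lemma 2(d) and (c). ∎

*Proof of Theorem 2.* For an arc set $E$, put $\Lambda(E)=\sum_{e\in E}c(e)\,|x(e)|$. Let $q=L2^{L-1}$. This is the mass of $Z_0$, of the positive nodes of $B_n$, of the positive nodes of $D_n$, and of the negative nodes of $D_n$. The negative nodes of $Z_n$ have mass $(L-1)q/2$.

Fix $A\in\mathcal A$. By Lemma 4(a) and (b), the arcs of $E_{D_0}$ whose label contains $A$ have total capacity at least that of the positive arcs in $E_{B_n}^A$. Similarly, the arcs of $E_{Z_0}$ whose label omits $A$ have total capacity at least that of the negative arcs in $E_{Z_n}^A$. Summing over $A$,
$$\Lambda(E_{D_0})\ge q,\qquad Lq-\Lambda(E_{Z_0})\ge\tfrac12(L-1)q.\tag{3.2}$$

The set $E_+\cup E_-$ has capacity $2q=L2^L$. It lies in $\bigcup_{A\in\mathcal A}E_{D_n}^A$, which has the same capacity by Lemma 4(b). The two sets are therefore equal, and the couplings from $E_{D_0}$ give
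$$\Lambda(E_+)+\Lambda(E_-)\ge L\,\Lambda(E_{D_0}).\tag{3.3}$$

Each arc of $E_{Z_0}$ is coupled to a positive arc with the same address, so its label contains its address. The label of a negative arc does not. Hence Lemma 4(c) gives
$$\Lambda(E_{Z_0})\ge\Lambda(E_+),\qquad\Lambda(E_{Z_0})\ge\Lambda(E_-)+q.\tag{3.4}$$

Combining (3.2)–(3.4),
$$(L+1)q\ \ge\ 2\Lambda(E_{Z_0})\ \ge\ \Lambda(E_+)+\Lambda(E_-)+q\ \ge\ L\,\Lambda(E_{D_0})+q\ \ge\ (L+1)q.$$
So equality holds in (3.3) and (3.4). This means that the couplings from $E_{D_0}$ to $E_{D_n}^A$, for $A\in\mathcal A$, and the coupling from $E_+$ to $E_{Z_0}$, all preserve labels. It also means that the coupling from $E_-$ to $E_{Z_0}$ adds exactly the address to the label.

Take any $e\in E_{D_0}$ and $A\in\mathcal A$. Follow the couplings from $e$ to an arc of $E_{D_n}^A$, on to $E_{Z_0}$, back to an arc of $E_{D_n}^A$ of the opposite sign, and back to an arc $e'\in E_{D_0}$. Then $x(e')$ differs from $x(e)$ in exactly the element $A$. Since $E_{D_0}$ is nonempty, all $2^L$ subsets of $\mathcal A$ occur as labels. Arcs with different labels have different tails. ∎

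## 4 Embedding a flow network in the HEC

**Theorem 3.** *For all large $n$ there is a family $\mathcal A$ of subsets of $[n]$, all of the same size, with*
$$|\mathcal A|\ge\left(1-O\!\left(\frac{\log^2n}{n}\right)\right)\binom{n}{\lfloor n/2\rfloor},$$
*that has the following property. For every proper flow network $\mathcal N$ with at most $n^3$ sources and sinks, there is an $S\in H_n$ such that, if $S$ is realized on $N$ vertices, then some flow network on at most $N$ vertices is $\mathcal A$-equivalent to $\mathcal N$.*

The network may have more sources and sinks than we have terminals. Also, no terminal can be set aside to control them, since that would halve the size of $\mathcal A$. We control them instead through the centres of heavy stars, which we call gates. Stars on sets of terminals are also the building blocks in [7, 10]. What has to be shown here is that the gates are present in every realization.

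### 4.1 The graph

Let $k$ be the least integer with $k\ge10^5\ln n$ and $k\equiv2\pmod4$. Choose disjoint sets $\Pi^+,\Pi^-,R\subseteq[n]$ with $|\Pi^+|=|\Pi^-|=100k$ and $|R|$ odd, leaving at most one terminal unused.

We use Hoeffding's inequality [6] in the following form. Let $\xi$ be a sum of $k$ independent $0/1$ variables, or the size of the intersection of a fixed $k$-set with a uniformly random subset of $[n]$ of given size. Then each tail of $\xi$ at distance $tk$ from its mean has probability at most $e^{-2t^2k}$.

In each of $\Pi^+$ and $\Pi^-$, choose $6n^3$ subsets of size $k$, called *blocks*, such that any two share at most $k/50$ elements. To see that this is possible, split the set into $k$ groups of 100 and let each block pick one random element from each group. A given pair fails with probability at most $e^{-2k/10^4}\le n^{-20}$.

Put $r=\lceil n/2\rceil+200k+1$. Every $r$-subset of $[n]$ contains more than half of $R$. Let $\mathcal A$ consist of the $r$-subsets that meet every block in more than $k/4$ and fewer than $3k/4$ elements. For large $n$, a random $r$-subset violates this for a given block with probability at most $2e^{-2k/25}$. So $|\mathcal A|\ge(1-1/n)\binom nr$. Since $r-n/2=O(\log n)$, the family has the size claimed in Theorem 3.

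Now let $\mathcal N$ be given. We make it undirected in the standard way. Add two vertices $s_0,t_0$, and replace each arc $uv$ of capacity $c$ by three edges $uv$, $s_0v$, $ut_0$, each of weight $c/2$. Call the result $G_0$. For a set $W$ containing $s_0$ but not $t_0$, these three edges contribute $3c/2$ to $\|C(W)\|$ if the arc leaves $W$, and $c/2$ otherwise.

Call the elements of $\Sigma\cup\Theta\cup\{s_0,t_0\}$ *ports*, and put
$$\operatorname{on}(X,Y)=\{s_0\}\cup X\cup(\Theta\setminus Y).$$
Because $\mathcal N$ is proper, the least weight of a cut in $G_0$ whose ports are exactly $\operatorname{on}(X,Y)$ is
$$c_0+F(X,Y),\tag{4.1}$$
where $c_0$ is a constant.

Introduce a new vertex $s$, and give each port a *leader* as follows.

- For $j\in[n]$, the ports $\sigma_j$ and $\tau_j$ have leader $j$.
- The ports $s_0$ and $\sigma_0$, and all undistinguished sinks, have leader $s$.
- The ports $t_0$ and $\tau_0$, and all undistinguished sources, have leader $\infty$.

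For each port $p$, introduce five new vertices, its *gates*, which have the same leader as $p$. Assign distinct blocks $\Pi_g$ to the gates $g$. The blocks are taken from $\Pi^+$ if $p\in\Sigma\cup\{t_0\}$, and from $\Pi^-$ otherwise.

The graph $G$ consists of $G_0$, the set $T$, the vertex $s$ and the gates, with the following additional edges. Parallel edges are merged.

- Each gate is joined to its port with weight $\alpha_1$, larger than the total weight of $G_0$.
- Each gate $g$ is joined to each element of $\Pi_g$ with weight $\alpha_2>\alpha_1$, and to its leader with weight $k\alpha_2/2$.
- The vertex $s$ is joined to each element of $R$ with weight $\alpha_3$, larger than the total weight of its other edges.

Let $S$ be the vector realized by $G$, and let $w$ be its weight function.

Say that a vertex is *on* if it lies in the cut under consideration, and *off* otherwise. In any min-cut for $I\subseteq T$, moving a single vertex cannot lower the weight. Since $|R|$ and $3k/2$ are odd, this gives three rules.

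- The vertex $s$ is on if and only if $|I\cap R|>|R|/2$.
- A gate $g$ is on if $|I\cap\Pi_g|>3k/4$, and off if $|I\cap\Pi_g|<k/4$. Otherwise it agrees with its leader.
- A port agrees with the majority of its five gates.

From now on we count $s$ as a gate too, with no leader or block. The *pattern* $\pi(I)$ is the set of gates that are on. It is monotone in $I$, and $\pi(T\setminus I)$ is the complement of $\pi(I)$. The extended terminals are adjacent only to gates, so
$$S_I=b(I,\pi(I))+\phi(\pi(I)).\tag{4.2}$$
Here $b(I,\pi)$ is the weight of the edges between $T$ and the gates that have exactly one end in $I\cup\pi$. The term $\phi(\pi)$ is the least weight of a cut in $G-T$ whose gates are exactly $\pi$.

Let $T_g$ be the set of neighbours of the gate $g$ in $T$. Thus $T_s=R$, and any other $T_g$ is $\Pi_g$ with at most one more element. Sets of at most two extended terminals have empty pattern. The bound on block intersections gives, for gates $g\ne g'$ and $u\in T$,
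$$\pi(T_g)=\pi(T_g-u)=\pi(T_g\setminus T_{g'})=\{g\},\qquad\pi(T_g\cup T_{g'})=\{g,g'\}.\tag{4.3}$$
If $|\pi(I)|\le2$, then all ports are off, and $I\cup\pi(I)$ is a min-cut for $I$ in $G$. This is the reason for giving each port five gates.

### 4.2 Rigidity of the gates

Let $G'$ be a graph realizing $S$ with as few vertices as possible. Let $w'$ be its weight function, and write $w'(u,U)$ for the total weight between a vertex $u$ and a set $U$. The minimal min-cuts $W_I$ are taken in $G'$. For each gate $g$ put
$$U_g=W_{T_g}\setminus T.$$

**Lemma 5.** *The sets $U_g$ are nonempty and pairwise disjoint. For every $u\in T$ and every gate $g$ we have $w'(u,U_g)=w(u,g)$, and $u$ has no other edges of positive weight in $G'$.*

*Proof.* Let $W$ be a min-cut for $\{u\}$ in $G'$. By Lemma 1(a), every $I\ni u$ has a min-cut containing $W$. Taking complements, every $I\not\ni u$ has a min-cut avoiding $W$. So contracting $W$ preserves $S$, and the choice of $G'$ forces $W=\{u\}$.

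Thus $\{u\}$ is the only min-cut for $\{u\}$, and $u$ has the same weighted degree $d_u=S_{\{u\}}$ in $G'$ as in $G$. Since $S_{\{u,v\}}=d_u+d_v$, no edge of positive weight joins two elements of $T$.

For $u\in T_g$, the set $W_{T_g}-u$ is a cut for $T_g-u$ of weight $S_{T_g}-d_u+2w'(u,U_g)$. By (4.2) and (4.3),
$$S_{T_g-u}=S_{T_g}-d_u+2w(u,g).$$
Hence $w'(u,U_g)\ge w(u,g)$. The same inequality is trivial for $u\notin T_g$. As $d_u=\sum_gw(u,g)$, the lemma follows once we show that the $U_g$ are disjoint.

Let $g\ne g'$ and $K=T_g\cap T_{g'}$. If $K$ is empty, Lemma 1(b) applies. Otherwise put $J=T_g\setminus K$ and $J'=T_{g'}\setminus K$. All sets between $J$ and $T_g$ have pattern $\{g\}$, so $S$ is modular on them by (4.2). By Lemma 1(a), the union $\bigcup_{u\in K}W_{J+u}$ is a min-cut for $T_g$, and so it contains $W_{T_g}$. The same holds for $g'$.

A vertex of $U_g\cap U_{g'}$ would therefore lie in $W_{J+u}\cap W_{J'+u'}$ for some $u,u'\in K$. By Lemma 1(b), $u=u'$.

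In $G$, the sets $J+u+g$ and $J'+u+g'$, their intersection and their union are all min-cuts, by (4.3) and the remark after it. No edge of $G$ joins $J+g$ to $J'+g'$. Indeed, $J'$ misses $T_g$ and $J$ misses $T_{g'}$. Two gates are adjacent only if one is $s$ and the other has leader $s$, and in that case $K$ is empty. Consequently
$$S_{J+u}+S_{J'+u}=S_{\{u\}}+S_{(J\cup J')+u}.$$
By Lemma 1(a), $W_{J+u}\cap W_{J'+u}$ is a min-cut for $\{u\}$ in $G'$. So it equals $\{u\}$ and contains no vertex of $U_g$, a contradiction. ∎

A vertex set of $G'$ *respects* a set $\pi$ of gates if it contains $U_g$ for every $g\in\pi$ and avoids $U_g$ for every other gate. Let $\phi'(\pi)$ be the least weight of a cut in $G'-T$ that respects $\pi$.

**Lemma 6.** *For every $I\subseteq T$ we have $\phi'(\pi(I))=\phi(\pi(I))$.*

*Proof.* By Lemma 5, the least weight of a cut for $I$ in $G'$ that respects $\pi(I)$ is $b(I,\pi(I))+\phi'(\pi(I))$. Comparing with (4.2), the claim holds for $I$ exactly when some min-cut for $I$ respects $\pi(I)$. Call such an $I$ *good*. Whether $I$ is good depends only on its pattern. Sets with pattern $\{g\}$ are good, as $W_{T_g}$ shows.

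We use the following criterion.

> Suppose that for both $I'=I$ and $I'=T\setminus I$, and for every $g\in\pi(I')$, there is a good $J\subseteq I'$ with $g\in\pi(J)$. Then $I$ is good.

To prove it, choose for each of these sets $J$ a min-cut respecting $\pi(J)$. Start with any min-cut for $I$. Add the chosen cuts with $J\subseteq I$, and then remove those with $J\subseteq T\setminus I$. By Lemma 1(a), applied to complements in the second stage, the result is still a min-cut for $I$.

The first stage puts in $U_g$ for all $g\in\pi(I)$, and the second takes out $U_g$ for all $g\notin\pi(I)$. The second stage does not affect the former sets, because $\pi(J)$ is disjoint from $\pi(I)$ when $J\subseteq T\setminus I$. This proves the criterion.

Let $g$ have leader $s$. Apply the criterion to $I=\Pi_g\cup R$, using the sets $\Pi_g$ and $R$, and the set $\Pi_{g'}\setminus\Pi_g$ for each other gate $g'$. Each of these has a one-element pattern. So sets with pattern $\{g,s\}$ are good.

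Finally, let $I'$ be arbitrary and $g\in\pi(I')$. If $g$ has leader $s$, then $I'\cap(\Pi_g\cup R)$ has pattern $\{g\}$ or $\{g,s\}$. Otherwise $I'\cap T_g$ has pattern $\{g\}$. So the criterion applies to every $I$. ∎

### 4.3 Recovering the network

*Proof of Theorem 3.* Call a pair $(X,Y)$ *attained* if some $\pi(I)$ consists of $s$ and the gates of the ports in $\operatorname{on}(X,Y)$. For $A\in\mathcal A$, every gate other than $s$ agrees with its leader when $I=A$, and $s$ is on. So $(X_A,Y_A)$ is attained.

Next, take $I$ to contain $R$, and choose its intersections with $\Pi^+$ and $\Pi^-$ separately. Within either set, the union of the blocks of at most two ports meets every other block in at most $k/5$ elements. That union therefore switches on the gates of exactly those ports. Its complement switches off the gates of exactly those ports. It follows that all pairs with $|X|,|Y|\le2$ are attained. So are the pairs
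$$(\Sigma,\varnothing),\quad(\Sigma-\sigma,\varnothing),\quad(\varnothing,\Theta),\quad(\varnothing,\Theta-\tau),\qquad\sigma\in\Sigma,\ \tau\in\Theta,\tag{4.4}$$
on which $F$ vanishes.

For an attained pair with pattern $\pi$, the value $\phi(\pi)$ is (4.1) plus $5k\alpha_2/2$ for each port with leader $s$ that is off.

Form a graph $G_0'$ from $G'-T$ as follows. For each port $p$, contract the five sets $U_g$ of its gates to a single vertex, and name it $p$. Merge $U_s$ into $s_0$. For each port $p$ with leader $s$, add an edge $pt_0$ of weight $5k\alpha_2/2$, which is cut exactly when $p$ is on.

Let $f(X,Y)$ be the least weight of a cut in $G_0'$ whose ports are exactly $\operatorname{on}(X,Y)$. By Lemma 6 there is a constant $c_1$ such that
$$f(X,Y)=c_1+F(X,Y)\quad\text{for all attained pairs.}\tag{4.5}$$

By Lemma 1, $f$ is submodular as a function of the set of ports that are on. Together with (4.4), this gives, for all $X,Y$ and all $\sigma\notin X$, $\tau\notin Y$,
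$$f(X+\sigma,Y)-f(X,Y)\ \ge\ f(\Sigma,\varnothing)-f(\Sigma-\sigma,\varnothing)=0,$$
$$f(X,Y+\tau)-f(X,Y)\ \ge\ f(\varnothing,\Theta)-f(\varnothing,\Theta-\tau)=0.$$
So $f$ is nondecreasing in both arguments. Hence $f(X,Y)$ is the least weight of any set that contains $X+s_0$ and avoids $Y+t_0$. In particular, a maximum flow from $s_0$ to $t_0$ in $G_0'$ has value $c_1$.

Let $\mathcal N'$ be the residual network of such a flow. If $W$ contains $s_0$ but not $t_0$, the arcs of $\mathcal N'$ leaving $W$ have total capacity $\|C(W)\|-c_1$. So a maximum flow in $\mathcal N'$ from $X+s_0$ to $Y+t_0$ has value $f(X,Y)-c_1$.

This value is zero for $(\Sigma,\varnothing)$ and for $(\varnothing,\Theta)$. Thus no source reaches $t_0$, and $s_0$ reaches neither a sink nor $t_0$. Every path of the maximum flow therefore runs from $X$ to $Y$. By (4.5), $\mathcal N'$ is $\mathcal A$-equivalent to $\mathcal N$. It has no more vertices than $G'$, which is a smallest realization of $S$. ∎

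## 5 The size of realizations

*Proof of Theorem 1.* We have $m_{ext}(n)\le m(n)\le M(n)$ by [1, Corollary 1]. Kleitman and Markowsky [9] proved that the binary logarithm of the number of all antichains of subsets of $[n]$ is $(1+O(\log n/n))\binom n{\lfloor n/2\rfloor}$. This gives the upper bounds.

For large $n$, take the family $\mathcal A$ of Theorem 3 and apply Theorem 2 to it. The resulting network has at most $n^3$ sources and sinks. Theorem 3 then gives a vector $S\in H_n$ all of whose realizations have at least $2^{|\mathcal A|}$ vertices. So $\log_2m(n)\ge|\mathcal A|$.

For the extreme rays we use an observation from [1, Section 5]. By Carathéodory's theorem, $S$ is a sum of at most $2^n-1$ vectors lying on extreme rays. Gluing their realizations along $T$ gives a realization of $S$. Hence $m(n)\le2^n\,m_{ext}(n)$, and $\log_2m_{ext}(n)\ge|\mathcal A|-n$. ∎

Problems 1 and 4 of [1] thus have negative answers. Counting the purifying vertex as a terminal gives the following restatement.

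**Corollary 1.** *The worst-case number of vertices in a smallest mimicking network for a weighted graph with $k$ terminals is*
$$2^{(1+o(1))\binom{k-1}{\lfloor(k-1)/2\rfloor}}.$$

There is also a consequence for computing $H_n$. Let $H_{N,n}$ be the convex hull of the vectors realizable on $N$ vertices, as in [1]. If $H_{N,n}=H_n$, then every extreme ray of $H_n$ is itself realizable on $N$ vertices. So these inner approximations do not exhaust the cone until $N$ reaches $m_{ext}(n)=2^{\Theta(2^n/\sqrt n)}$.

## 6 Conclusion

Merging the vertices that no minimal min-cut separates is, in the worst case, asymptotically optimal in the exponent among all ways of realizing a point of the HEC. The result is asymptotic, and the construction needs $n$ to be large. It is consistent with the small values $m_{ext}(n)=2,3,5,6,11$ found in [1] for $n\le5$.

Two questions remain. The first is Problem 5 of [1], which our proof does not settle, because a face may require large graphs even if every facet containing it is spanned by small ones.

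**Problem 1.** Let $m_{ine}(n)$ be the least $N$ such that every facet of $H_n$ is spanned by vectors realizable on $N$ vertices. Is $m_{ine}(n)$ also doubly exponential?

The second concerns the error term in Theorem 1. In the lower bound, it comes from working at distance $O(\log n)$ above the middle level of the Boolean lattice.

**Problem 2.** Determine the order of growth of $\log_2\big(M(n)/m(n)\big)$.
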